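\documentclass[leqno]{article}
\usepackage{amssymb,amsmath}
\title{\bf Non-self-dual Galois representations\\ of conductor one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{demo}[1]{\par\medskip\noindent{\bf #1}\enspace}{\hfill$\square$\par\medskip}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\cO{{\cal O}}
\def\cM{{\cal M}}
\def\cX{{\cal X}}
\def\cY{{\cal Y}}
\def\cZ{{\cal Z}}
\def\cF{{\cal F}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frob}{Frob}
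\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}
\maketitle

This paper concerns geometric representations of $G_\Q=G(\bar\Q|\Q)$ of conductor one, that is,
$\ell$-adic representations which are unramified outside $\ell$ and crystalline at $\ell$. By the
conjectures of Fontaine--Mazur and Langlands, the irreducible ones should correspond to the
algebraic cuspidal automorphic representations of $\GL_n$ of level one. To our knowledge, all
examples found so far, on either side, are self-dual up to a twist. We show that on the Galois
side there are others.

\medskip
Chenevier and Lannes (\cite{C-L}, th.\ F) classified the level one algebraic cusp forms of
motivic weight $\leq 22$, and all of them are self-dual. The forms counted by Chenevier--Renard
\cite{C-R} and Chenevier--Ta\"{\i}bi \cite{C-T} come from classical groups and are self-dual by
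construction. The forms of weight zero of Boxer, Calegari and Gee \cite{BCG} are self-dual as
well. Problem~1 of \cite{C-T} asks for the number of level one forms with given weights and for
the number of self-dual ones among them, and no case seems to be known in which the two numbers
differ. If ramification is allowed, non-self-dual representations can be cut out of the
cohomology of a variety by an automorphism, as in the work of van Geemen and Top \cite{G-T}. We
use the same device, and the difficulty is to avoid ramification.

\begin{itheorem}\label{i1}
There is a smooth projective variety $P$ over $\Q$ with the following property. For every
sufficiently large prime number $\ell$, the $G_\Q$-module $H^*(P_{\bar\Q},\bar\Q_\ell)$ has an
irreducible constituent $\rho$ such that

\smallskip
{\rm (i)} $\rho$ is unramified outside $\ell$ and crystalline at $\ell$,

{\rm (ii)} $\rho^\vee\not\cong\rho\otimes\chi$ for every character $\chi$ of $G_\Q$.
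\end{itheorem}

We do not prove that $\rho$ is automorphic, so the existence of a non-self-dual algebraic cusp
form of level one follows only under the reciprocity conjecture. Nor do we claim that the
Hodge--Tate weights of $\rho$ are distinct, or that $P$ itself has good reduction everywhere.

\medskip
The main step is the construction of a local system on the arithmetic surface
\[
S=\PP^1_\Z-\{0,1,\infty\}=\Spec\Z\Big[\lambda,\frac1{\lambda(1-\lambda)}\Big].
\]
As observed by T.~Saito (see \cite{Ih}), $S$ is simply connected. The familiar geometric local
systems on the thrice-punctured line, such as that of the Legendre family, all have a bad prime.
Ours has none.

\begin{itheorem}\label{i2}
There is a local system $V$ of\/ $\Q$-vector spaces on $S(\C)$, of geometric origin and with
non-solvable monodromy group, such that for every prime number $\ell$ the local system
$V\otimes\Q_\ell$ comes from a lisse sheaf on $S[1/\ell]$.
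\end{itheorem}

This has a consequence for three-point coverings. Those whose group is an $\ell$-group have good
reduction outside $\ell$, by Grothendieck's specialization theorem. Non-solvable examples with
two bad primes are known, and Roberts (\cite{Ro}, \S1.3) notes the lack of examples with a single
bad prime in the case of alternating and symmetric groups over $\Q$. Our groups are linear groups
in characteristic $\ell$.

\begin{itheorem}\label{i3}
For every sufficiently large prime number $\ell$ there is a connected Galois covering of\/
$\PP^1_{\bar\Q}$, branched only over $0,1,\infty$, whose group is not solvable and which has good
reduction at every prime not dividing $\ell$.
\end{itheorem}

The fibre of $V$ at $\lambda$ is the cohomology, with coefficients in $\Sym^{10}H^1(E)$, of a
moduli space of genus one double coverings $E\to\PP^1$ with marked points over
$0,1,\lambda,\infty$. This space has bad reduction at $2$. In section~\ref{family} we give a model
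whose singularities lie over the supersingular curve $E_0$ in characteristic~$2$. In
section~\ref{two} we show that $\Aut(E_0)$ acts trivially on the vanishing cycles. As this group
has no invariants in $\Sym^{10}H^1(E_0)$, they do not contribute. Theorems~\ref{i2} and~\ref{i3}
are proved in section~\ref{mono}, and theorem~\ref{i1} in section~\ref{nsd}. The last step uses
the list of finite $3$-transitive groups, and hence the classification of finite simple groups.

\section{Tame sheaves}\label{tame}

We begin with some standard consequences of Abhyankar's lemma.

\begin{lemma}\label{abh}
Let $B$ be a smooth $\Z[1/\ell]$-scheme, $C\to B$ a smooth relative curve and $s\subset C$ a
disjoint union of sections.

\smallskip\noindent
{\rm (i)} The normalization of $C$ in a finite \'etale covering of $C-s$ is smooth over $B$.
\'Etale locally at a point of $s$ of residue characteristic $p$, it is a disjoint union of
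coverings obtained by extracting a root of order prime to $p$ of an equation of $s$.

\smallskip\noindent
{\rm (ii)} If $\cF$ is a lisse $\Q_\ell$-sheaf on $C-s$, its extension by zero is universally
locally acyclic over $B$. If moreover $C$ is proper over $B$, the direct images of $\cF$ with
compact support are lisse on $B$.
\end{lemma}

\begin{demo}{Proof:}
The generic points of $s$ have characteristic $0$, so every covering is tamely ramified along
$s$. Now (i) is \cite{SGA1}, Exp.\ XIII, \S5, and (ii) follows from \cite{Fin}, Appendice, 1.3.3
and 2.4.
\end{demo}

We call a scheme {\bf elementary} if it is obtained from $\Spec\Z$ by repeatedly replacing a
scheme $B$ with the complement of finitely many disjoint sections in $\PP^1_B$. Examples are
$S=M_{0,4}$, the moduli schemes $M_{0,n}$ of $n$ distinct ordered points on a line, and fibre
products of these over $S$ along forgetful maps. Induction and the Leray spectral sequence give
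the

\begin{corol}\label{elem}
Let $U$ be elementary and let $\cF$ be a lisse $\Q_\ell$-sheaf on $U[1/\ell]$. For every prime
$p\neq\ell$ the representations $H^i_c(U_{\bar\Q},\cF)$ are unramified at $p$ and are identified
with $H^i_c(U_{\bar\F_p},\cF)$.
\end{corol}

Let $\cM$ be the moduli stack of elliptic curves over $\Z$. After inverting any integer $N\geq3$,
each stack in this paper becomes the quotient of a scheme by a finite group, by means of level
$N$ structures. Its $\Q_\ell$-cohomology is the invariant part of the cohomology of that scheme.
Base change, the K\"unneth formula and the trace formula therefore apply, points being counted
with the weight $1/\#\Aut$.

\section{A family of threefolds}\label{family}

Put $(x_1,x_2,x_3)=(0,1,\lambda)$ and consider the vectors $e_i=(1,x_i)$, $i=1,2,3$, and
$e_4=(0,1)$. Any two of them form a basis of $\cO_S^2$. Let $T$ be a scheme which is \'etale over
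$\cM\times S$, and let $E\to T$ be the corresponding elliptic curve, with origin $O$.

\begin{defi}
Let $X$ be the projective $T$-scheme of tuples $(P_0,P_1,P_2,P_3,\varphi)$, where $P_i\in E$ and
\[
\varphi:\ \cO^2\longrightarrow H^0(E,L),\qquad L=\cO_E(P_0+O),
\]
is a nonzero linear map, taken up to scalars, such that $\varphi(e_i)$ vanishes at $P_i$ for
$i=1,\dots,4$. Here $P_4=O$.
\end{defi}

Thus $X$ is cut out by four equations in a $\PP^3$-bundle over $E^4$. Equivalently, $X$ is the
quotient by translations of the scheme $\hat X\cong X\times_TE$ of tuples
$(L,P_1,\dots,P_4,\varphi)$ with $L$ of degree $2$ and $P_4$ arbitrary. This description is
symmetric in the four indices.

Let $Z_0\subset X$ be the fibre over the origin of $E^4$. It is the locus where
$P_1=\dots=P_4$ and $L=\cO(2P_1)$. For $1\leq i\leq4$, let $Z_i\cong E$ be the locus where the
three points $P_k$ with $k\in\{1,\dots,4\}-\{i\}$ are equal to one point $P$, $L=\cO(2P)$ and
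$\varphi(e_i)=0$. The subschemes $Z_1,\dots,Z_4$ are pairwise disjoint.

If $\varphi$ has rank $2$, it defines a map $E\to\PP^1$ of degree $2$ which sends
$P_1,\dots,P_4$ to four distinct points. We call a point of $X$ {\bf special} if $\varphi$ has
rank $2$ and this map is ramified at all of $P_1,\dots,P_4$. By the Hurwitz formula, a special
point has characteristic $\neq2$. It satisfies $j(E)=j_\lambda$, where
\[
j_\lambda=256\,\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}\in\cO(S).
\]

\begin{lemma}\label{smoothX}
$X\to T$ is smooth of relative dimension $3$ at every non-special point outside
$Z_0\cup\dots\cup Z_4$. The morphism $X\to S$ is smooth at the special points.
\end{lemma}

\begin{demo}{Proof:}
We work at a geometric point of $\hat X$. Let $I$ be the set of $i$ such that $\varphi(e_i)$ is
zero or has a double zero at $P_i$. The point $P_i$ enters only the $i$-th equation, and for
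$i\notin I$ the derivative of that equation with respect to $P_i$ is nonzero. So it suffices to
show that the linear forms $\psi\mapsto\psi(e_i)(P_i)$, $i\in I$, on the space of linear maps
$\psi$ are independent.

If $\varphi$ has rank $2$, these forms are proportional to $e_i\otimes e_i^\perp$, where
$e_i^\perp$ is a linear form with kernel spanned by $e_i$. They are distinct points of a smooth
conic, so any three are independent. The case $\#I=4$ is that of a special point.

Suppose that $\varphi$ has rank $1$, with image spanned by a section $s$. At most one
$\varphi(e_i)$ is zero. If $s$ has two distinct zeros, then $\#I\leq1$, and we are done because
$L$ has no base point. If $s$ has a double zero $P$, then $P_i=P$ whenever $\varphi(e_i)\neq0$,
and the point lies on one of $Z_0,\dots,Z_4$.

Finally, over $\Z[1/2]$ the stack of genus one double coverings of $\PP^1$ with points over four
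given sections is the quotient by ${\mathbb G}_m$ of the scheme of tuples $(\Delta,y_1,\dots,y_4)$,
where $\Delta$ is a separable binary quartic and $y_i^2$ is its value at the $i$-th section. These
four values are independent linear forms in $\Delta$, so this stack is smooth over $S[1/2]$. The
rank $2$ locus of $X[1/2]$ is \'etale over it.
\end{demo}

Next we write down equations near $Z_0$, working locally on $T$. Choose a Weierstrass equation,
with coefficients $a_1,a_2,\dots$ and parameter $t=-x/y$ at $O$, and put $t_i=t(P_i)$. Let $s_0$
be the canonical section of $L=\cO(P_0+O)$. For $P_0$ near $O$, complete it to a basis $s_0,s_1$
of $H^0(E,L)$ such that $s_1/s_0=x$ when $P_0=O$. Then
\[
s_0/s_1=t(t-t_0)\,u(t,t_0),\qquad u(t,0)=1+a_1t+\cdots,
\]
with a unit $u$. The fourth equation says that $\varphi(e_4)=\beta s_0$ for some $\beta$. Hence
\[
\varphi(e_i)=c_is_0-\delta s_1,\qquad c_i=\alpha+\beta x_i\qquad(i=1,2,3),
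\]
for some $\alpha,\delta$, and the remaining equations are
\begin{equation}\label{eqX}
c_i\,t_i(t_i-t_0)\,u(t_i,t_0)=\delta\qquad(i=1,2,3).
\end{equation}
We eliminate $\delta$. Near $Z_0$ this embeds $X$ into $E^4\times\PP^1$, the coordinates on
$\PP^1$ being $(\alpha:\beta)$.

Let $X'$ be the blow-up of $X$ along $Z_0$. On a chart of the blow-up of $E^4$ at the origin,
write $t_i=\varepsilon w_i$, where $\varepsilon$ is an equation of the exceptional divisor
$\PP^3_T$ and one of the $w_i$ is $1$. We claim that $X'$ is given there by
\begin{equation}\label{eqX'}
c_1F_1=c_2F_2=c_3F_3,\qquad F_i=f_i\cdot u(\varepsilon w_i,\varepsilon w_0),\quad
f_i=w_i(w_i-w_0).
\end{equation}
Indeed, the locus $\varepsilon=0$ in (\ref{eqX'}) is $\Sigma\times_ST$, where
\[
\Sigma=\{c_1f_1=c_2f_2=c_3f_3\}\subset(\PP^3\times\PP^1)_S .
\]
For fixed $(\alpha:\beta)$ at most one $c_i$ vanishes, so these two quadrics meet the plane
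$w_0=0$ in a finite set. Thus the fibres of $\Sigma\to S$ are surfaces, and $\varepsilon$ is a
non-zero-divisor on the complete intersection (\ref{eqX'}) and on its fibres over $T$. This
proves the claim. It also shows that the exceptional divisor
\[
D=\Sigma\times_ST
\]
is a relative Cartier divisor on $X'$. The coordinates $(w_0:\dots:w_3)$ and $(\alpha:\beta)$ on
$D$ do not depend on the choice of $t$ and $s_1$. In particular, {\it automorphisms of elliptic
curves act trivially on the factor $\Sigma$.}

The strict transform $Z_i'\cong Z_i$ meets $D$ in a section, which comes from a section $z_i$ of
$\Sigma$. For $i\leq3$ it is given by $c_i=0$ and $w_k=0$ $(k\neq i)$. For $i=4$ it is given by
$\beta=0$ and $w=(2:1:1:1)$.

\begin{lemma}\label{sigma}
A geometric fibre of\/ $\Sigma\to S$ is smooth outside $z_1,\dots,z_4$, except for one further
point $z_0$ in characteristic $2$. At $z_0$ we have
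\[
w_0=0,\qquad w_1+w_2+w_3=0,\qquad c_1f_1\neq0,
\]
and the only linear relation between the differentials of the equations, up to a scalar, is
$\sum_im_i\,d(c_if_i)=0$ with $m_i=w_i^2$.
\end{lemma}

\begin{demo}{Proof:}
At a singular point there is a vector $(m_1,m_2,m_3)\neq0$ with $\sum m_i=0$ and
$\sum m_i\,d(c_if_i)=0$. The last condition means
\[
m_ic_i(2w_i-w_0)=0\quad(i=1,2,3),\qquad \sum m_ic_iw_i=\sum m_if_i=\sum m_ix_if_i=0 .
\]
At least two of the $m_i$ are nonzero. Let $\kappa$ be the common value of the $c_if_i$.

Suppose that some $c_i$, say $c_1$, vanishes. Then $f_2=f_3=0$, so $2w_i-w_0=\pm w_0$ for $i=2,3$.
Hence $w_0=0$, then $w_2=w_3=0$, and the point is $z_1$.

Now suppose that no $c_i$ vanishes. For at least two indices $i$ we have $2w_i=w_0$, and so
$f_i=-w_i^2$. If $\kappa=0$, all the $w_k$ vanish, which is impossible. If $\beta=0$, then for
such an $i$ and all $k\in\{1,2,3\}$ we have $0=f_k-f_i=(w_k-w_i)^2$, and the point is $z_4$.

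If $\beta\neq0$, the $c_i$ are distinct. So the two coordinates with $2w_i=w_0$ are distinct,
which forces characteristic $2$ and $w_0=0$. Then $c_iw_i^2=\kappa$ for all $i$, the elements
$w_1,w_2,w_3$ are distinct and nonzero, and the conditions become
\[
\sum m_i=\sum m_iw_i^{-1}=\sum m_iw_i^2=0 .
\]
The first two determine $m$ up to a scalar. The determinant of the system is a unit times
$w_1+w_2+w_3$, and when it vanishes $m_i=w_i^2$ is a solution. Finally, $\sum w_i=0$ is equivalent
to $\sum c_i^{-1}=0$, i.e.\ to $\alpha^2=\lambda\beta^2$. This determines the point.
\end{demo}

Let $Y$ be the blow-up of $X'$ along $Z_1'\cup\dots\cup Z_4'$. It coincides with $X'$ near the
points of $D$ lying over $z_0$.

\begin{prop}\label{smoothY}
The projective morphism $Y\to T$ is smooth except at the special points and at the points
$(z_0,\theta)\in D$ for which $\theta\in T$ has characteristic $2$ and $E_\theta$ is
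supersingular. In particular, it is smooth over the locus $j(E)\neq j_\lambda$, and $Y[1/2]$ is
smooth over $S$.
\end{prop}

\begin{demo}{Proof:}
We first treat the points over $Z_i'$. By symmetry we may take $i=1$, and we normalize $\beta=1$.
Near a point of $Z_1-Z_0$ we have $s_0(P_1)\neq0$. The equations are (\ref{eqX}) for $i=2,3$,
together with $c_1=\delta\cdot(s_1/s_0)(P_1)$. After eliminating $\delta$, the latter defines a
smooth hypersurface of $E^4\times\PP^1$, in which $Z_1$ is given by $t_0=t_2=t_3=0$. Inside this
hypersurface $X$ is a divisor whose initial form along $Z_1$ is
\[
t_2(t_2-t_0)-\lambda\,t_3(t_3-t_0).
\]
Near $Z_1'\cap D$ the same holds in the chart $w_1=1$, with the hypersurface $c_1F_1=c_2F_2$ and
with $w_0,w_2,w_3$ in place of $t_0,t_2,t_3$. Since $\lambda(1-\lambda)$ is a unit, this form
defines a smooth conic in every characteristic. So the exceptional divisor is a smooth conic
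bundle over $Z_1'$, and $Y$ is smooth over $T$ along it.

The scheme $X'$ is smooth over $T$ wherever its divisor $D$ is. By lemmas \ref{smoothX} and
\ref{sigma}, only the points $(z_0,\theta)$ remain. Put $G=\sum m_ic_iF_i$, with the constants
$m_i$ of lemma~\ref{sigma}. On the ambient space over $\theta$ we find, at the point $z_0$,
\begin{equation}\label{dG}
dG=\sum_i m_i\,\kappa\,a_1w_i\;d\varepsilon=\kappa\,w_1w_2w_3\cdot a_1\;d\varepsilon ,
\end{equation}
because $\sum w_i=0$ implies $\sum w_i^3=3w_1w_2w_3$. Hence $Y\to T$ is smooth at $(z_0,\theta)$
if $a_1\neq0$. In characteristic $2$ the coefficient $a_1$ is the Hasse invariant. It vanishes
exactly when $j(E)=0$, and $j_\lambda=0$ in this characteristic.
\end{demo}

The construction is canonical. It therefore defines a stack $\cY$ which is representable and
proper over $\cM\times S$.

\section{Vanishing cycles in characteristic two}\label{two}

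Let $\HH$ be the tenth symmetric power of the first $\Q_\ell$-cohomology of the universal elliptic
curve, and use the same letter for its pullbacks. Let $f:\cY\to S$ be the projection and put
\[
V^i=R^if_!\,\HH\qquad\hbox{on }S[1/2\ell].
\]
In this section we prove

\begin{theorem}\label{extends}
For all $\ell$ and $i$, the sheaf\/ $V^i$ is lisse and extends to a lisse sheaf on $S[1/\ell]$.
\end{theorem}

We need a local computation. Let $R$ be a strictly henselian discrete valuation ring in which
$\ell$ is invertible. For an $R$-scheme $W$ of finite type, write $\Phi_W$ for the complex of
vanishing cycles of the constant sheaf $\Q_\ell$. The class of an effective Cartier divisor
$D\subset W$ defines a Gysin map $\Q_{\ell,D}(-1)[-2]\to\Q_{\ell,W}$, and hence a map
$\Phi_D(-1)[-2]\to\Phi_W$. This map is compatible with \'etale localization and with
automorphisms of the pair $(W,D)$.

\begin{lemma}\label{gysin}
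Let $B$ be a smooth $R$-scheme, $g$ a non-zero-divisor on $B$, and $b$ a geometric point of the
special fibre of $B_0=\{g=0\}$. Let $W=\{\varepsilon\psi=g\}\subset B\times\A^2$ and
$D=\{\varepsilon=0\}\subset W$. Then the Gysin map
\[
\Phi_{D,y}(-1)[-2]\longrightarrow\Phi_{W,y}
\]
is an isomorphism at the point $y=(b,0,0)$.
\end{lemma}

\begin{demo}{Proof:}
Compactify $W$ to the conic bundle $\pi:\bar W=\{\varepsilon\psi=g\nu^2\}\to B$ in
$B\times\PP^2$. The subscheme $\bar D=\{\varepsilon=g=0\}\cong B_0\times\PP^1$ is a Cartier divisor
extending $D$. It has degrees $1$ and $-1$ on the two components of a singular fibre. So its class
generates the kernel of the trace map $R^2\pi_*\Q_\ell\to\Q_\ell(-1)$, a sheaf of rank one on
$B_0$. Consequently the cone of the composite
\[
\Q_{\ell,B_0}(-1)[-2]\longrightarrow R\pi_*\Q_{\ell,\bar D}(-1)[-2]\longrightarrow R\pi_*\Q_\ell
\]
has the cohomology sheaves $\Q_\ell$ and $\Q_\ell(-1)$. It has no vanishing cycles, because $B$ is
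smooth. By proper base change, the composite
\[
\Phi_{B_0,b}(-1)[-2]\longrightarrow R\Gamma(\pi^{-1}(b),\Phi_{\bar D})(-1)[-2]\longrightarrow
R\Gamma(\pi^{-1}(b),\Phi_{\bar W})
\]
is an isomorphism. Now $\pi$ is smooth at all points of $\pi^{-1}(b)$ other than $y$. Hence the
last term is $\Phi_{W,y}$, and the second arrow factors through the Gysin map on the stalks at
$y$. Since $\bar D\to B_0$ is smooth, $\Phi_{B_0,b}\to\Phi_{D,y}$ is an isomorphism. The lemma
follows.
\end{demo}

\begin{demo}{Proof of theorem \ref{extends}:}
Let $h:\cY\to\A^1\times S$ be the proper morphism given by the $j$-invariant. Let $K$ be the
extension by zero of $Rh_*\HH$ to $\PP^1\times S[1/\ell]$, so that $Rf_!\HH$ is the direct image
of $K$.

By proposition~\ref{smoothY}, the cohomology sheaves of $Rh_*\HH$ are lisse outside the locus
$j(j-1728)(j-j_\lambda)=0$. This locus is finite over $S$ and does not meet the section
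$j=\infty$. By lemma~\ref{abh}, $K$ is universally locally acyclic over $S[1/\ell]$ near this
section. Over $S[1/2\ell]$ it is also locally acyclic along $\A^1$, because there $\cY$ is smooth
over $S$ and $h$ is proper. So the $V^i$ are lisse. This settles the case $\ell=2$.

Let $\ell$ be odd, and let $\xi$ be the generic point of the fibre of $S$ over $2$. By the
Zariski--Nagata purity theorem, it is enough to show that the inertia group at $\xi$ acts trivially
on $V^i$. This will follow if $K$ has no vanishing cycles over $\cO_{S,\xi}$. By \cite{Fin}, 3.7,
we may check this over a complete discrete valuation ring $R$ which dominates $\cO_{S,\xi}$ and
has algebraically closed residue field.

From now on let $T$ be the modular curve of full level $3$ over $R$, and let $Y\to T$ be the
pullback of $\cY$. By proposition~\ref{smoothY}, $Y$ is smooth over $R$ except at the points
$y=(z_0,\theta)$ of the special fibre with $\theta$ supersingular. There is only one supersingular
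curve $E_0$ in characteristic $2$. Hence these points form a single orbit of $\GL_2(\F_3)$, with
stabilizer $\Gamma=\Aut(E_0)$. The vanishing cycles of $K$ are therefore concentrated at $j=0$,
where their cohomology groups are
\begin{equation}\label{phi}
\big(H^i(\Phi_{Y,y})\otimes\Sym^{10}H^1(E_0,\Q_\ell)\big)^\Gamma .
\end{equation}

We claim that, \'etale locally at $y$, the pair $(Y,D)$ is of the form considered in
lemma~\ref{gysin}. Lift the $m_i$ to elements of $R$ with sum zero. In the smooth ambient scheme
of (\ref{eqX'}), $Y$ is defined by $G=\sum m_ic_iF_i$ and $G'=c_1F_1-c_2F_2$. On the divisor
$\varepsilon=0$ these restrict to functions $g$ and $g'$ which come from a chart of
$(\PP^3\times\PP^1)_R$. By lemma~\ref{sigma}, $dg=0$ and $dg'\neq0$ at $z_0$. So $B=\{g'=0\}$ is
smooth over $R$ near $z_0$, and $A=\{G'=0\}$ is smooth over $T$ near $y$. The divisor
$\varepsilon=0$ in $A$ is $B\times_RT$.

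As $B$ is smooth, the projection $B\times_RT\to B$ extends \'etale locally to a morphism $A\to B$.
Pulling back $g$ by it, we can write
\[
G=g-\varepsilon\psi
\]
with a function $\psi$ on $A$. Let $T_s$ be the special fibre of $T$. Along the curve
$\{z_0\}\times T_s$, the differential of $G$ relative to $T$ is $-\psi\,d\varepsilon$. By
(\ref{dG}), the restriction of $\psi$ to this curve is a unit times the Hasse invariant. It has a
simple zero at $\theta$, by Igusa's theorem (\cite{K-M}, 12.4.3). Hence the morphism
$A\to B\times\A^2$ defined by $\varepsilon$ and $\psi$ is \'etale at $y$. This proves the claim.

Lemma~\ref{gysin} now gives a $\Gamma$-equivariant isomorphism
$\Phi_{D,y}(-1)[-2]\cong\Phi_{Y,y}$. The projection $D\to\Sigma_R$ is smooth and
$\Gamma$-invariant. Therefore $\Gamma$ acts trivially on the cohomology of
$\Phi_{D,y}=\Phi_{\Sigma_R,z_0}$, and hence on that of $\Phi_{Y,y}$.

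It remains to show that $\Sym^{10}H^1(E_0,\Q_\ell)$ has no $\Gamma$-invariants. The group
$\Gamma\cong{\rm SL}_2(\F_3)$ acts faithfully on $H^1(E_0,\Q_\ell)$ with determinant $1$. The
elements $\pm1$ have trace $11$ on the tenth symmetric power. The other $22$ elements have order
$3$, $4$ or $6$, and each of them has trace $-1$. The sum of the traces is zero, so (\ref{phi})
vanishes.
\end{demo}

\begin{remark}\rm
By Eichler's correspondence, the last computation expresses the fact that there is no newform of
weight $12$ on $\Gamma_0(2)$. The even $k$ for which $\Sym^k$ has no $\Gamma$-invariants are
$2$, $4$ and $10$. The argument of the next section needs a cusp form of level one and weight
$k+6$, which leaves only $k=10$.
\end{remark}

\section{Monodromy}\label{mono}

We have not yet excluded that the sheaves $V^i$ are constant. For a finite field $\F$ of odd
characteristic and $\lambda\in S(\F)$, put
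\[
N_\F(\lambda)=\sum_{y\in\cY_\lambda(\F)/\cong}\frac{\tr(\Frob_y\,|\,\HH_y)}{\#\Aut(y)}
=\sum_i(-1)^i\tr(\Frob_\lambda\,|\,V^i_\lambda).
\]
This is a rational number which does not depend on the prime $\ell$, taken invertible in $\F$.

\begin{prop}\label{nonconst}
There is an odd prime $q$ such that, for $\F=\F_{q^3}$, the function $N_\F$ on $S(\F)$ is not
constant.
\end{prop}

\begin{demo}{Proof:}
Take $\ell=2$ and consider the virtual representations of $G_\Q$
\[
A=\sum_i(-1)^i[H^i_c(\cY_{\bar\Q},\HH)],\qquad A_0=\sum_i(-1)^i[V^i_{\lambda=-1}],\qquad
A'=([\Q_\ell(-1)]-2)\,A_0 .
\]
Suppose that the proposition is false. Then, by corollary~\ref{elem} and the trace formula,
$\Frob_q^3$ has the same trace on $A$ and on $A'$ for every odd prime $q$. By Chebotarev's theorem
the same is true of every cube in $G_\Q$. The image of $G_\Q$ has an open pro-$2$ subgroup, all of
whose elements are cubes. So $A=A'$ as virtual representations of an open subgroup of $G_\Q$.

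Call a Hodge--Tate representation {\it narrow} if its weights lie in an interval of length $14$.
This property passes to subquotients, Tate twists and restrictions to open subgroups. The
compactly supported cohomology of a variety of dimension $\leq14$ is narrow. By passing to fibre
powers of the universal curve, the same follows for $H^*_c(W_{\bar\Q},\HH)$, if $W$ is
representable over $\cM_\Q$ and of dimension $\leq4$. It also follows for the cohomology of
$\cM_{\bar\Q}$ with compact support and coefficients in $\Sym^k$, $k\leq13$. In particular, all
constituents of $A'$ are narrow.

Let ${\cal E}^4\to\cM_\Q$ be the fourth fibre power of the universal curve. If $P_1,\dots,P_4$ have
distinct images under the map defined by $\cO(P_0+O)$, then they determine $\lambda$ and
$\varphi$. So the rank $2$ locus of $\cY_\Q$ is isomorphic to a dense open substack of
${\cal E}^4$. Its complement has dimension $\leq4$ in both stacks; in $\cY_\Q$ this holds because
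the rank $1$ locus and the exceptional divisors have relative dimension $2$ over $\cM\times S$.
Hence, up to narrow representations, $A$ is the Euler characteristic of
$H^*_c({\cal E}^4_{\bar\Q},\HH)$.

The cohomology of the fibres of ${\cal E}^4\to\cM_\Q$ is a sum of Tate twists of the $\Sym^k$,
$k\leq4$, and $\Sym^4$ occurs exactly once, in degree $4$. By the Clebsch--Gordan rule,
\[
A\equiv-[H^1_c(\cM_{\bar\Q},\Sym^{14})]\equiv-[\rho_{16}]
\]
modulo narrow representations. Here $\rho_{16}$ is the representation attached by Deligne
\cite{De} to the cusp form of weight $16$ and level one. Its two Hodge--Tate weights differ by
$15$. It remains irreducible on every open subgroup, because the form does not have complex
multiplication (\cite{Ri}, \S4). This contradicts $A=A'$.
\end{demo}

\begin{demo}{Proof of theorem \ref{i2}:}
Let $V$ be the direct sum of the Betti counterparts of the $V^i$, and let $r$ be its rank. It is a
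direct summand of the relative cohomology with compact support of a family of varieties, namely
$Y\times_TE^{10}$ at level $3$. By theorem~\ref{extends}, $V\otimes\Q_\ell$ comes from a lisse
sheaf on $S[1/\ell]$ for every $\ell$. Choose a lattice and let $\Pi\subset\GL_r(\Z)$ be the
monodromy group.

Let $\gamma\in\Pi$ be the local monodromy at $0$, $1$ or $\infty$. For each $\ell$ choose a lisse
$\Z_\ell$-lattice ${\cal L}_\ell$ in the sheaf on $S[1/\ell]$. By lemma~\ref{abh}\,(i), the order
of $\gamma$ on ${\cal L}_\ell/\ell$ is prime to every $p\neq\ell$. So the characteristic polynomial
of $\gamma$ is congruent to $(X-1)^r$ modulo every $\ell$, and $\gamma$ is unipotent. Thus the
Zariski closure of $\Pi$ is generated by unipotent elements and is connected.

If $\Pi$ were solvable, it would be unipotent by the Lie--Kolchin theorem. The irreducible
constituents of the $V^i$ on $S_\Q$ would then be geometrically trivial, hence pulled back from
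$\Spec\Q$. All the functions $N_\F$ would be constant, contrary to proposition~\ref{nonconst}.
\end{demo}

\begin{demo}{Proof of theorem \ref{i3}:}
By a theorem of Zassenhaus \cite{Za}, the derived length of a solvable subgroup of $\GL_r$ over a
field is at most a constant $d=d(r)$. The $d$-th derived group of $\Pi$ contains an element
$\neq1$, and this element is $\neq1$ modulo all large $\ell$. For such $\ell$ the image of $\Pi$ in
$\GL_r(\F_\ell)$ is not solvable. The same holds for its image in the automorphism group of
${\cal L}_\ell/\ell$, since the two modules have the same semisimplification.

Let $S'\to S[1/\ell]$ be a finite \'etale Galois covering whose group is the monodromy group of
${\cal L}_\ell/\ell$. By lemma~\ref{abh}\,(i), the normalization of $\PP^1_{\Z[1/\ell]}$ in $S'$ is
smooth over $\Z[1/\ell]$, and in each fibre it is a tame covering branched only over $0,1,\infty$.
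A connected component of its geometric generic fibre has the required properties.
\end{demo}

\section{A non-self-dual representation}\label{nsd}

We now deduce theorem~\ref{i1}. Fix $q$ and $\F=\F_{q^3}$ as in proposition~\ref{nonconst}, and
write $N=N_\F$ and $n=q^3+1$. Let $\sigma$ be the automorphism $\lambda\mapsto1/(1-\lambda)$ of
$S$, which has order $3$, and put
\[
\Lambda_\pm=\{\lambda\in S(\bar\F_q)\;|\;\lambda^q=\sigma^{\pm1}(\lambda)\}\subset S(\F).
\]
Both sets are stable under $G(\F|\F_q)$. The set $\Lambda_+$ has $q+1\geq4$ elements, while
$\Lambda_+\cap\Lambda_-$ consists of fixed points of $\sigma$ and has at most two.

For an ordered quadruple $I$ of distinct elements of $\{1,\dots,n\}$, let
$\pi_I:M_{0,n}\to M_{0,4}=S$ be the forgetful map, and put $\pi=\pi_{(1,2,3,4)}$. The next lemma
applies the principle, familiar from graph theory (cf.\ \cite{Lo}), that weighted counts of
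configurations separate the orbits of the automorphism group.

\begin{lemma}\label{chiral}
There are quadruples $I_1,\dots,I_m$, not necessarily distinct, such that the function
\[
\Psi(\lambda)=\sum_{x\in M_{0,n}(\F),\ \pi(x)=\lambda}\ \ \prod_{k=1}^mN(\pi_{I_k}(x))
\]
satisfies $\sum_{\lambda\in\Lambda_+}\Psi(\lambda)\neq\sum_{\lambda\in\Lambda_-}\Psi(\lambda)$.
\end{lemma}

\begin{demo}{Proof:}
View $N$ as a function on ordered quadruples of distinct points of $\PP^1(\F)$, and let $G$ be the
group of all permutations of $\PP^1(\F)$ which preserve it. Then $G$ contains $\PGL_2(\F)$, so it
is $3$-transitive. It is not $4$-transitive, because $N$ is not constant.

A finite $3$-transitive group of degree $n>24$ contains the alternating group, or has degree a
power of $2$, or has socle $\PSL_2(\F_{n-1})$ in its natural action (see \cite{Ca}, \S5). Here
$n\geq28$, and $n$ has the odd factor $q^2-q+1$. So we are in the last case. The quotient of $G$
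by its socle is then solvable, and hence the socle is the given perfect subgroup $\PSL_2(\F)$.
Therefore $G$ is contained in its normalizer ${\rm P\Gamma L}_2(\F)$.

A point of $M_{0,n}(\F)$ is an enumeration of $\PP^1(\F)$, up to $\PGL_2(\F)$. Attach to it the
vector $v(x)=(N(\pi_I(x)))_I$. If $v(x)=v(x')$, the two enumerations differ by an element of $G$,
so $\pi(x)$ and $\pi(x')$ are conjugate over $\F_q$.

Choose $x^0$ with $\pi(x^0)\in\Lambda_+-\Lambda_-$. Choose a polynomial with rational coefficients
which takes the value $1$ at $v(x^0)$ and the value $0$ at the finitely many other vectors $v(x)$.
Its sum over the points $x$ with $\pi(x)\in\Lambda_+$ is positive, and its sum over those with
$\pi(x)\in\Lambda_-$ is zero. So the two sums differ for at least one of its monomials.
\end{demo}

\begin{demo}{Proof of theorem \ref{i1}:}
Let $\cX$ be the fibre product over $M_{0,n}$ of the pullbacks of $\cY\to S$ by
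$\pi_{I_1},\dots,\pi_{I_m}$. Let $\cF$ be the tensor product of the $m$ sheaves $\HH$ on $\cX$, and
write $\pi$ also for the composite $\cX\to M_{0,n}\to S$. By the K\"unneth formula,
$\Psi(\lambda)$ is the trace of the Frobenius of $\F$ on $H^*_c(\cX_\lambda,\cF)$. Here and below,
traces on cohomology are alternating sums. Put
\[
\cZ=\{(y_1,y_2,y_3)\in\cX^3\;|\;\pi(y_2)=\sigma\pi(y_1),\ \pi(y_3)=\sigma\pi(y_2)\},
\]
\[
H=H^*_c(\cZ_{\bar\Q},\cF\boxtimes\cF\boxtimes\cF)\otimes\bar\Q_\ell .
\]
The cyclic permutation $\tau$ of the three factors acts on $H$ and commutes with $G_\Q$.

\medskip
{\it The constituents of $H$ have conductor one.} Let $U\subset M_{0,n}^3$ be defined by the same
two equations as $\cZ$. It is an elementary scheme. Over $U[1/2\ell]$, the direct images with
compact support of $\cF\boxtimes\cF\boxtimes\cF$ under $\cZ\to U$ are sums of tensor products of
pullbacks of the $V^i$. By theorem~\ref{extends}, they extend to lisse sheaves on $U[1/\ell]$. By
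corollary~\ref{elem} and the Leray spectral sequence, every irreducible constituent of $H$ is
unramified outside $\ell$. For the same reason, $H$ is identified with the cohomology of the fibre
of $\cZ$ at any odd prime $p\neq\ell$, compatibly with $\tau$ and Frobenius.

Adding level $3$ structures and fibre powers of the universal curves, we see that $H$ is a direct
summand of the cohomology with compact support of a variety over $\Q$ which does not depend on
$\ell$. By resolution of singularities, its constituents occur in the cohomology of finitely many
smooth projective varieties, again independent of $\ell$. Let $P$ be their product. From now on,
let $\ell\neq q$ be a prime of good reduction for $P$. By Faltings' theorem \cite{Fa}, the
constituents of $H$ are crystalline at $\ell$. So they all satisfy (i).

\medskip
{\it Two different traces.} For an odd prime $p\neq\ell$ and $k=0,\pm1$, put
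\[
b_k(p)=\tr(\tau^k\Frob_p\,|\,H).
\]
This is a rational number, by the trace formula for a twisted form of $\cZ_{\F_p}$. Let $p=q$ and
let $F$ be the $q$-power Frobenius. The fixed points of $\tau^{-1}F$ and of $\tau F$ are the
triples
\[
(y,Fy,F^2y)\ \hbox{ with }\pi(y)\in\Lambda_+,\qquad(y,F^2y,Fy)\ \hbox{ with }\pi(y)\in\Lambda_-,
\]
respectively, where $y\in\cX(\F)$ and $\tau(y_1,y_2,y_3)=(y_2,y_3,y_1)$. The local term at such a
point is the trace of $F^3$ on $\cF_y$. So $b_1(q)$ and $b_{-1}(q)$ are the two sums of
lemma~\ref{chiral}, in some order, and
\begin{equation}\label{differ}
b_1(q)\neq b_{-1}(q).
\end{equation}

\medskip
{\it Conclusion.} Suppose that every irreducible constituent $\rho$ of $H$ satisfies
$\rho^\vee\cong\rho\otimes\chi$ for some character $\chi$. Then $\chi$ occurs in
$\rho^\vee\otimes\rho^\vee$, so it is unramified outside $\ell$ and crystalline at $\ell$. By class
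field theory, it is a power of the cyclotomic character.

Fix an isomorphism $\bar\Q_\ell\cong\C$, and let $p\neq2,\ell$ be a prime of good reduction for
$P$. If $\rho$ occurs in $H^w(P_{\bar\Q},\bar\Q_\ell)$, the eigenvalues of $\Frob_p$ on $\rho$ have
absolute value $p^{w/2}$. This determines $\chi$, and shows that the multiset of eigenvalues is
stable under $a\mapsto p^w/a=\bar a$. So $\Frob_p$ has real trace on every constituent of $H$.

Let $\omega$ be a primitive cube root of unity. The trace of $\Frob_p$ on the $\omega$-eigenspace
of $\tau$ in $H$ is
\[
\tfrac13\big(b_0(p)+\omega^{-1}b_1(p)+\omega\,b_{-1}(p)\big).
\]
This number is real and the $b_k(p)$ are rational, so $b_1(p)=b_{-1}(p)$. This holds for all but
finitely many $p$. By Chebotarev's theorem, the continuous class functions
$g\mapsto\tr(\tau g\,|\,H)$ and $g\mapsto\tr(\tau^{-1}g\,|\,H)$ on $G_\Q$ are equal. Evaluating
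them at a Frobenius element at $q$ contradicts (\ref{differ}). Hence some constituent of $H$
satisfies (ii).
\end{demo}

\begin{thebibliography}{SGA1}

\bibitem[BCG]{BCG} G.~Boxer, F.~Calegari, T.~Gee, {\it Cuspidal cohomology classes for
$\GL_n(\Z)$}, arXiv:2309.15944.

\bibitem[Ca]{Ca} P.~J.~Cameron, {\it Finite permutation groups and finite simple groups}, Bull.\
London Math.\ Soc.\ 13 (1981), 1--22.

\bibitem[C-L]{C-L} G.~Chenevier, J.~Lannes, {\it Automorphic forms and even unimodular lattices},
Springer, 2019.

\bibitem[C-R]{C-R} G.~Chenevier, D.~Renard, {\it Level one algebraic cusp forms of classical groups
of small rank}, Mem.\ Amer.\ Math.\ Soc.\ 237 (2015).

\bibitem[C-T]{C-T} G.~Chenevier, O.~Ta\"{\i}bi, {\it Discrete series multiplicities for classical
groups over $\Z$ and level $1$ algebraic cusp forms}, Publ.\ Math.\ IH\'ES 131 (2020), 261--323.

\bibitem[De1]{De} P.~Deligne, {\it Formes modulaires et repr\'esentations $\ell$-adiques},
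S\'eminaire Bourbaki, Exp.\ 355 (1969).

\bibitem[De2]{Fin} P.~Deligne, {\it Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, with an
appendix by L.~Illusie, in: SGA $4\frac12$, Lecture Notes in Math.\ 569, Springer, 1977.

\bibitem[Fa]{Fa} G.~Faltings, {\it Crystalline cohomology and $p$-adic Galois-representations}, in:
Algebraic analysis, geometry, and number theory, Johns Hopkins Univ.\ Press, 1989, 25--80.

\bibitem[G-T]{G-T} B.~van Geemen, J.~Top, {\it A non-selfdual automorphic representation of
$\GL_3$ and a Galois representation}, Invent.\ Math.\ 117 (1994), 391--401.

\bibitem[Ih]{Ih} Y.~Ihara, {\it Horizontal divisors on arithmetic surfaces associated with Belyi
uniformizations}, in: The Grothendieck theory of dessins d'enfants, London Math.\ Soc.\ Lecture
Note Ser.\ 200, 1994.

\bibitem[K-M]{K-M} N.~Katz, B.~Mazur, {\it Arithmetic moduli of elliptic curves}, Ann.\ of Math.\
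Studies 108, Princeton, 1985.

\bibitem[Lo]{Lo} L.~Lov\'asz, {\it The rank of connection matrices and the dimension of graph
algebras}, European J.\ Combin.\ 27 (2006), 962--970.

\bibitem[Ri]{Ri} K.~Ribet, {\it Galois representations attached to eigenforms with Nebentypus}, in:
Modular functions of one variable V, Lecture Notes in Math.\ 601, Springer, 1977.

\bibitem[Ro]{Ro} D.~P.~Roberts, {\it Hurwitz--Belyi maps}, Publ.\ Math.\ Besan\c{c}on (2018),
25--67.

\bibitem[SGA1]{SGA1} A.~Grothendieck, {\it Rev\^etements \'etales et groupe fondamental}, Lecture
Notes in Math.\ 224, Springer, 1971.

\bibitem[Za]{Za} H.~Zassenhaus, {\it Beweis eines Satzes \"uber diskrete Gruppen}, Abh.\ Math.\
Sem.\ Univ.\ Hamburg 12 (1938), 289--312.

\end{thebibliography}

\end{document}
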